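\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{dfn}{\medskip\refstepcounter{thm}\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof.\ }}{\hfill$\square$\medskip}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Oct{\mathbb O}\def\Sp{{\mathcal S}}
\def\M{{\bf M}}\def\d{{\rm d}}\def\pd{\partial}\def\w{\wedge}
\def\de{\delta}\def\ep{\epsilon}\def\ga{\gamma}\def\si{\sigma}\def\la{\lambda}
\def\al{\alpha}\def\be{\beta}\def\ka{\kappa}\def\vp{\varphi}\def\ls{\lesssim}
\def\supp{\mathop{\rm supp}}\def\dist{\mathop{\rm dist}}\def\tr{\mathop{\rm tr}}
\def\an#1{\langle#1\rangle}
\begin{document}
\title{Uniqueness of tangent cones for\\ special Lagrangian 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

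Families of special Lagrangian 3-folds (SL 3-folds) in a Calabi--Yau 3-fold develop singularities. Both the Strominger--Yau--Zaslow picture of Mirror Symmetry \cite{SYZ} and Joyce's proposal for counting SL homology spheres \cite{Joy1} depend on knowing what these look like. The first approximation to an SL 3-fold $N$ at a singular point is a {\it tangent cone}, a limit of dilations $r_i^{-1}N$ with $r_i\to0$. Compactness provides such limits only along subsequences. So before one can speak of {\it the} local model of a singularity, one has to know that the limit is independent of the sequence.

Simon \cite{Sim1} proved this, for any minimal submanifold, when one tangent cone has multiplicity one and is smooth away from its vertex. But SL 3-folds do not stay within this class. The explicit examples of Joyce \cite{Joy2} include singular points whose tangent cone is a plane of multiplicity two. They also include 3-folds whose tangent cone at infinity is a doubled $T^2$-cone, or two planes meeting along a line, one with arbitrarily large multiplicity.

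In this paper we prove that {\it an SL 3-fold has a unique tangent cone at every point}. Here an SL 3-fold means any special Lagrangian integral current in a Calabi--Yau 3-fold. Nothing is assumed about the multiplicity, singularities or integrability of the cone. The same holds for associative 3-folds in $G_2$-manifolds, and at infinity for SL or associative 3-folds in $\C^3$ or $\R^7$ with cubic volume growth. This is Theorem \ref{main}, our main result.

For area-minimizing currents of dimension two, uniqueness is due to White \cite{Whi}. In dimension three it was known outside a set of zero length, by De Lellis, Minter and Skorobogatova \cite{DMS} and Krummel and Wickramasekera \cite{KW}; see \cite{MPSS} for semicalibrated currents. Certain cylindrical cones were treated by Simon \cite{Sim3}, Sz\'ekelyhidi \cite{Sze}, and Collins and Li \cite{CL}. The closest result to ours is that of Li \cite{Li}. He proves uniqueness in $\C^3$ for multiplicity one cones whose links are immersed with transverse double points, assuming integrability and a condition on the intersection graph.

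Our proof rests on an inequality of \L ojasiewicz type for {\it all} integral 2-cycles in the 6-sphere, Theorem \ref{loj}. The intersection of $N$ with a small sphere is nearly pseudoholomorphic, and in \S\ref{s2} we define a {\it defect} measuring the error. The difficulty is that this cycle may have many sheets, joined by unboundedly many handles, so that it lies in no finite-dimensional family.

Sections \ref{s3}--\ref{s5} remove the handles. In \S\ref{s3} we bound a coarse form of total curvature, by integrating an exact 4-form over pairs of points. Zhang \cite{Zha} has used the displacement between two points to bound the genus of exactly pseudoholomorphic curves, and our estimate is a version of this idea for approximate ones. Section \ref{s4} describes the cycle where the coarse curvature is small. In \S\ref{s5} we replace it by a surface of bounded genus, losing only a constant factor in the defect.

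Sections \ref{s6} and \ref{s7} deal with bounded genus. Using loop groups \cite{DPW,Uhl}, we show that harmonic maps on a neck $zw=\tau$ depend analytically on $1/\log|\tau|$ and $\tau\log|\tau|$. Similar logarithmic dependence appears in the work of Traizet \cite{Tra}. This places the problem in an o-minimal structure, where we can argue as in Kurdyka's gradient inequality \cite{Kur}. For earlier \L ojasiewicz inequalities near simple bubble trees, see Rupflin \cite{Rup}. We deduce the main theorem in \S\ref{s8}.

\section{Special Lagrangian 3-folds and cycles in $\Sp^6$}
\label{s2}

We begin with the calibrations of Harvey and Lawson \cite{HL}. For currents and varifolds we refer to \cite{Fed,Sim2}. Identify $\R^7$ with the imaginary octonions in $\Oct$, and put $\vp(u,v,w)=\an{u\times v,w}$.

\begin{dfn} An oriented 3-plane in $\R^7$ is {\it associative} if its oriented orthonormal bases $n,e_1,e_2$ satisfy $n=e_1\times e_2$. A {\it $G_2$-structure} on a 7-manifold is a smooth metric and cross product, isomorphic at each point to those on $\R^7$. An {\it associative $3$-fold} is a locally integral 3-current without boundary whose tangent planes are almost everywhere associative. An {\it SL $3$-fold} in a Calabi--Yau 3-fold $(M,\omega,\Omega)$ is a locally integral 3-current without boundary calibrated by ${\rm Re}\,\Omega$.
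\end{dfn}

On $\R\oplus\C^3$ we have $\vp=\d t\w\omega+{\rm Re}\,\Omega$, so an SL 3-fold in $M$ is associative in $\R\times M$. Associative 3-folds have locally bounded mean curvature. Hence the monotonicity formula holds, and tangent cones exist at every point.

The unit sphere $\Sp^6$ has an almost complex structure $J_pv=p\times v=pv$ and a 2-form $\si_p=\vp(p,\cdot,\cdot)$, with $\d\si=3\vp$. For a tangent 2-plane $T=e_1\w e_2$, with $e_1,e_2$ orthonormal, put $\zeta=e_2-Je_1$. Then
\begin{equation}
|\zeta|^2=2\bigl(1-\si(T)\bigr),\qquad\text{and}\qquad \d\si(\,\cdot\,,T)=0\ \text{ if }\zeta=0.
\label{basic}
\end{equation}

\begin{dfn} A {\it cycle} is a closed integral 2-current $X$ in $\Sp^6$. Write $\M(X)$ for its mass, $F(X)=\int_X\si$, and $D(X)=\M(X)-F(X)$ for its {\it defect}. For a map $u$ from a Riemann surface to $\Sp^6$ put $E(u)=\frac12\int|\d u|^2$, $F(u)=\int u^*\si$ and
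\[
D(u)=E(u)-F(u)={\textstyle\frac12\int}|u_y-u\times u_x|^2.
\]
\end{dfn}

Let $\ell_k(t)$ be the $k$-fold iterated logarithm of $1/t$. For small $t>0$ put $g_k(t)=t/(\ell_1\cdots\ell_{k-1}\ell_k^2)$, so that $(1/\ell_k)'=g_k/t^2$. Extend each $g_k$ to a continuous, strictly increasing function on $[0,1]$. If $c_k>0$ decrease fast enough, then $G=\sum c_kg_k$ is continuous and strictly increasing, and
\begin{equation}
\int_0^1G(t)t^{-2}\,\d t<\infty,\qquad g_k(t)=o(G(t))\ \text{ as $t\to0$, for every }k.
\label{G}
\end{equation}

Most of our arguments concern sequences. We usually omit the index $i$, and pass to subsequences without comment. We write $A\ls B$ or $A=O(B)$ if $A\le CB$ with $C$ independent of $i$, and $A\ll B$ if $A/B\to0$. On a domain of size $r$, compact subsets and $C^k$ norms are understood after dilating the domain by $r^{-1}$.

\section{An estimate for pairs of points}
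\label{s3}

\subsection{Regularizing a cycle}

Fix $\Lambda>0$; constants in \S\ref{s3}--\S\ref{s5} may depend on it. Let $X$ be a cycle with $\M(X)\le\Lambda$ and $D(X)\le\de^2$, where $\de>0$ is small. We first improve $X$ by a penalized minimization, in the spirit of \cite{CiLe}. Let $Y$ be a cycle minimizing
\[
D(Y)+|F(Y)-F(X)|+{\mathcal F}(Y-X)^2,
\]
where $\mathcal F$ is the flat norm. It exists by the compactness theorem, as $\M=D+F$ is bounded on a minimizing sequence. Comparison with $X$, and with $Y+\pd B$ for an integral 3-current $B$ in $\Sp^6$, gives
\begin{gather}
D(Y)+|F(Y)-F(X)|\le\de^2,\label{reg1}\\
D(Y)\le D(Y+\pd B)+|F(\pd B)|+2\de\,\M(B)+\M(B)^2.\label{reg2}
\end{gather}
From now until the end of \S\ref{s5}, $Y$ is such a cycle.

Apply \eqref{reg2} to the flow of a vector field. Since $|F(\pd B)|\le3\M(B)$, we see that $Y$ has mean curvature $O(1)$ in $\R^7$. Let $P$ be open and closed in $\supp Y\cap B_s(p)$, with $p\in P$ and $s\le1$. Then by \cite[\S17--\S18]{Sim2} the mass of $P$ is comparable to $s^2$, and smooth functions $g\ge0$ satisfy
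\begin{equation}
g(p)\ls s^{-2}\int_Pg+\int_0^st^{-2}\int_{P\cap B_t(p)}\bigl(|\nabla g|+g\bigr)\,\d t.
\label{mean}
\end{equation}
Here integrals use the mass measure of $Y$, and $\nabla$ is the tangential gradient. In particular only boundedly many components of $\supp Y\cap B_{2s}(x)$ meet $B_s(x)$, and these are open in $\supp Y$.

\subsection{Coarse total curvature}

Write $T_p$ for the unit tangent 2-vector of $Y$ at $p$, and define a measure $\nu$ by
\[
\nu(U)=\int_{p\in U}\Bigl(\de^{-2}|\zeta(p)|^2+\de^{-4}\int_{|q-p|<\de}|T_p-T_q|^2\Bigr).
\]

\begin{prop} We have $\nu(\Sp^6)\ls1$.
\label{pairs}
\end{prop}

\begin{proof} For $p,q\in\Sp^6$ put $W=(q-p,\de)\in\Oct\oplus\C$ and $n=W/|W|$. Let $I$ be the orthogonal complex structure on $\Oct\oplus\C$ given by left multiplication by $p$ on $\Oct$ and by $i$ on $\C$. Then $\psi=\d\an{\d n,In}$ is a smooth exact 2-form on $\Sp^6\times\Sp^6$.

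Let $T_p=e_1\w e_2$ and $T_q=e_3\w e_4$, write $\pd_j$ for the derivative along $e_j$, and let $\perp$ denote projection orthogonal to $n$ and $In$. Put
\[
\ka_j=\tfrac12I(\pd_jI)n\qquad\text{and}\qquad\be_j=(\pd_jW)^\perp/|W|-\ka_j.
\]
Then $|\ka_1|,|\ka_2|\le\frac12$ and $\ka_3=\ka_4=0$. As $(\pd_jn)^\perp=\be_j+\ka_j$ and $(\pd_j(In))^\perp=I(\be_j-\ka_j)$, we find that
\[
\psi_{jk}=2\an{I\be_j,\be_k}-2\an{I\ka_j,\ka_k}.
\]

Let $m=1+|\zeta|^2/\de^2$, so that $\int_Ym\ls1$. Since $e_4-pe_3=\zeta(q)+(q-p)e_3$, we have $|\be_4-I\be_3|^2\ls m(q)$. Similarly $|\be_2-I\be_1|^2\ls m(p)$. So with $N_1=|\be_1|^2+|\be_2|^2$ and $N_2=|\be_3|^2+|\be_4|^2$,
\[
\psi_{12}=N_1+O(m(p)),\quad\psi_{34}=N_2+O(m(q)),\quad
\psi_{13}\psi_{24}-\psi_{14}\psi_{23}=4\an{A,B},
\]
where $A=I\be_1\w I\be_2$ and $B=\be_3\w\be_4$. The integrals of $\psi$ over $Y\times\{q\}$ and $\{p\}\times Y$ vanish. Hence $\int_pN_1\ls1$ for each $q$, and $\int_qN_2\ls1$ for each $p$. The integral of $\psi\w\psi$ over $Y\times Y$ also vanishes, and therefore
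\[
\iint\bigl(N_1N_2-4\an{A,B}\bigr)\ls\iint\bigl(m(p)N_2+m(q)N_1+m(p)m(q)\bigr)\ls1.
\]

As $N_1\ge2|A|$ and $N_2\ge2|B|$, the integrand on the left is at least $4(|A||B|-\an{A,B})\ge0$. Now suppose $|q-p|<\de$. The map $Lv=(v,0)^\perp/|W|$ on $\Oct$ commutes with $I$, and $|v|/2\de\le|Lv|\le|v|/\de$. We have $B=L_*T_q$ and $A=L_*(Ie_1\w Ie_2)+O(\de^{-1})$, where $Ie_1\w Ie_2=T_p+O(|\zeta(p)|)$. It follows that
\[
|T_p-T_q|^2\ls\de^4\bigl(|A||B|-\an{A,B}\bigr)+|\zeta(p)|^2+\de^2.
\]
Integrate this, using the fact that $Y$ has mass $O(\de^2)$ in $B_\de(p)$.
\end{proof}

We shall use $\nu$ in the following way. If $B$ is a ball of radius $\de/2$ centred on $\supp Y$, and $T_B$ is the average of $T$ over $B$, then
\begin{equation}
\int_B|T-T_B|^2\ls\de^2\nu(B).
\label{tilt}
\end{equation}

\section{The structure of $Y$ where $\nu$ is small}
\label{s4}

\subsection{Pieces}

Let $(z,w)\in\C\times\C^2$ be normal coordinates at a point of $\Sp^6$, defined by a unitary frame. Consider graphs $w=\ga(z)$ over a disc of small radius $r$, lying within $O(r)$ of the origin, with $|\d\ga|\le1$. Such a graph is $J$-holomorphic if and only if $\bar\pd\ga={\mathcal N}(z,\ga,\d\ga)$, where $\mathcal N$ is smooth and vanishes when $(z,\ga)=0$. Solutions, and differences of solutions, satisfy the usual interior estimates. The Cauchy integral and the contraction mapping theorem give:
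\begin{itemize}
\item[$(*)$] If $\ga=O(r)$ in $C^2$ and $\bar\pd\ga-{\mathcal N}=O(\ep/r)$ in $C^1$, with $\ep\ll r$, then $\ga$ is within $O(\ep)$ in $C^1$ of an exact solution.
\end{itemize}

\begin{dfn} Let $\ga$ be a solution over a disc $\Delta$ of radius $r$, let $h\le r$, and put $v=w-\ga(z)$. A {\it piece} of $Y$ with {\it core} $\ga$, {\it radius} $r$ and {\it height} $h$ is a closed subset $P$ of the {\it tube} $\{z\in\Delta,\ |v|\le h\}$ which is an open subset of $\supp Y$. It is {\it centred at} $p$ if $p\in P$ is the origin of coordinates and $\Delta=\{|z|<r\}$.

We identify $P$ with the restriction of $Y$ to $P$. This has no boundary over $\Delta$, and so projects to an integer multiple of $\Delta$, the {\it degree} of $P$. Let $T_0$ be the plane field $\d v=0$. The {\it excess} of a current in the tube is $e=\frac12\int|T-T_0|^2$, computed in the Euclidean metric on $(z,v)$. It is the mass minus the signed area of the projection.
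\end{dfn}

Let $\omega_v$ be the standard K\"ahler form in the variable $v$. In the tube we have
\begin{gather}
1-\si(T)\ls|T-T_0|^2+h^2,\qquad|\omega_v(T)|\ls|T-T_0|^2,\label{pt1}\\
|\d\si(\xi,T)|\ls|\xi|\bigl(|T-T_0|+h\bigr),\label{pt2}\\
|T-T_0|^2\le C_1\,\omega_v(T)+C_2\bigl(1-\si(T)+h^2\bigr).\label{pt3}
\end{gather}
Indeed, $T_0$ is $J$-complex at $v=0$, and $J$ varies by $O(h)$ as $v$ varies. With \eqref{basic} this gives \eqref{pt1} and \eqref{pt2}. At $v=0$, the structure which $J$ induces on the quotient by $T_0$ is within $O(r)$ of $i$. So $\omega_v(T')$ is comparable to $|T'-T_0|^2$ for complex lines $T'$ there. Any $T$ is within $O(|\zeta|+h)$ of such a $T'$, and $\omega_v(T)$ is quadratic in $\d v|_T$. This gives \eqref{pt3}.

Multiply \eqref{pt3} by $\chi(z)^2$, for a cutoff function $\chi$, and integrate over $P$. By Stokes' Theorem $|\int_P\chi^2\omega_v|\ls hr^{-1}\int_P\chi|T-T_0|$. As $\M(P)\ls r^2$, we get
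\begin{equation}
e\ls D(P)+h^2\qquad\text{over compact subsets of }\Delta.
\label{cacc}
\end{equation}
Suppose that $D(P)+h^2\ll r^2$, and that $P$ has a point over a fixed compact subset of $\Delta$. Then \eqref{cacc} and the lower mass bound show that {\it $P$ has positive degree}.

\begin{lem} Let $c$ be a closed Lipschitz curve in the tube, lying over a circle of radius $s$, with winding number $k=O(1)$ and length $l=2\pi ks+b$, where $b\ls s$. Then $c$ bounds a Lipschitz disc in the tube with excess $O(sb)$.
\label{cone}
\end{lem}

\begin{proof} Take the cone on $c$ with vertex $(z_0,v_0)$, where $z_0$ is the centre of the circle and $v_0$ is a value of $v$ on $c$. If $k\ge1$, the variation of $v$ along $c$ is at most $(l^2-(2\pi ks)^2)^{1/2}\ls(sb)^{1/2}$. So the cone has area at most $\frac12l(s^2+Csb)^{1/2}=\pi ks^2+O(sb)$. If $k\le0$ then $l+2\pi|k|s=b$, and both the area and $|k|s^2$ are $O(sb)$.
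\end{proof}

\subsection{Limits of thin pieces}

\begin{prop} Let $P_i$ be pieces with $h\ll r\to0$, $D(P)\ll h^2$ and $\de r^2\ls h$. In the coordinates $(z/r,v/h)$, a subsequence converges as currents to a positive holomorphic chain $S$, and the supports converge locally in Hausdorff distance.
\label{thin}
\end{prop}

\begin{proof} Let $\tilde e_j$ and $\tilde\zeta$ be the images of $e_j$ and $\zeta$ in the new coordinates. There $J$ converges uniformly to $i$. Also $\int_P|\tilde e_j|^2\ls1$ locally, by \eqref{cacc}, and $\int_P|\tilde\zeta|^2\ls D(P)/h^2\to0$. So the rescaled currents have locally bounded mass, and as $\tilde e_2=J\tilde e_1+\tilde\zeta$ their limit $S$ is a closed positive integral current of type $(1,1)$. It is a holomorphic chain by King's theorem \cite{King}.

Let $g\ge0$ be a smooth, compactly supported function of $(z/r,v/h)$ vanishing on $\supp S$. The K\"ahler form in these coordinates is at least $cr^{-2}-C|\tilde\zeta|^2$ on $\tilde e_1\w\tilde e_2$. Testing against $g$ times this form gives
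\begin{equation}
r^{-2}{\textstyle\int_P}\,g\to0.
\label{gmass}
\end{equation}
It remains to show that $\sup_Pg\to0$.

Fix $z_0$ in a compact subset, let $e(s)$ be the excess of $P$ over $|z-z_0|<s$, and suppose $e(2s)\le s^2$. By the coarea formula there is $s'\in[s,2s]$ for which the slice of $P$ over $|z-z_0|=s'$ has length at most $2\pi s'\deg P+(e(2s)-e(s))/s$. Split this slice into closed curves \cite[4.2.25]{Fed} and fill them using Lemma \ref{cone}. This gives a current $R$ with excess $e_R\ls e(2s)-e(s)$.

Let $P'$ be the part of $P$ over $|z-z_0|<s'$. The homotopy $(z,tv)$ gives $R-P'=\pd B$ with $\M(B)\ls hs^2$, and by \eqref{pt2}
\begin{equation}
|F(\pd B)|\ls hs\bigl(e(s')+e_R\bigr)^{1/2}+h^2s^2.
\label{vert}
\end{equation}
Now $\int_{P'}\omega_v=\int_R\omega_v$, so \eqref{pt1} and \eqref{pt3} give $e(s')\ls D(P')+e_R+h^2s^2$. We bound $D(P')$ using \eqref{reg2}, \eqref{pt1}, \eqref{vert} and $\de r^2\ls h$, and obtain
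\[
e(s)\ls e(2s)-e(s)+h^2s^2/r^2.
\]
Hence $e(s)\le\theta e(2s)+Ch^2s^2/r^2$ for a fixed $\theta<1$.

We iterate, starting from \eqref{cacc}. For some $\al\in(0,1)$ we get $e(s)\ls h^2(s/r)^{2\al}$, down to the scale at which this bound is comparable to $s^2$. Below that scale we use the mass bound for balls. So for all $p\in P$ over a compact subset, and all $s\le cr$,
\[
\int_{P\cap B_s(p)}|\nabla v|^2\ls h^2(s/r)^{2\al}.
\]
As $|\nabla g|\ls r^{-1}+h^{-1}|\nabla v|$, equations \eqref{mean} and \eqref{gmass} give $\limsup\sup_Pg\ls(s/r)^\al$ for each fixed value of $s/r$. Now let $s/r\to0$.
\end{proof}

\subsection{Comparing and joining cores}

In the next two lemmas $U$ is a region of $\Sp^6$ and $b=b_i$ satisfies
\begin{equation}
r\to0,\qquad b\ll\min(r,\de),\qquad\de^2\bigl(\nu(U)+r^2\bigr)\ls b^2.
\label{hyp}
\end{equation}

\begin{lem} Assume \eqref{hyp}. Let $P,P'$ be pieces of positive degree and height $O(b)$ over the same disc of radius $r$, with cores $\ga,\ga'$, whose $\de$-neighbourhoods lie in $U$. Then, for a subsequence:
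\begin{itemize}
\item[{\rm(a)}] $r^{-1}\ga(r\,\cdot\,)$ converges to an affine map.
\item[{\rm(b)}] $m=\min(|\ga-\ga'|/\de,\frac1{10})$ converges in measure to a constant. If this is less than $\frac1{10}$, then $\ga-\ga'$ is a constant plus $O(b)$ in $C^3$ on compact subsets.
\end{itemize}
\label{cores}
\end{lem}

\begin{proof} Cover a compact subset, with bounded overlap, by discs $\Delta'$ of radius $d$, a small multiple of $\min(r,\de)$. The part of $P$ over $\Delta'$ projects onto $\Delta'$, and lies in a ball $B$ of radius $\de/2$ centred at one of its points. These balls have bounded overlap. Writing $T_\ga$ for the tangent plane of the core, \eqref{tilt} and \eqref{cacc} give
\[
\sum_{\Delta'}\int_{\Delta'}|T_\ga-T_B|^2\ls b^2\ll d^2.
\]
The rescaled cores converge smoothly. If their limit were not affine, the left hand side would be at least $cd^2$. This proves (a).

If $|\ga-\ga'|<\de/10$ somewhere in $\Delta'$, the part of $P'$ over $\Delta'$ lies in the same ball $B$. So $g=\ga-\ga'$ satisfies $\int_{\{|g|<\de/10\}}|\d g|^2\ls b^2$ on compact subsets. Hence $\int|\d m|^2\to0$, and $m$ converges to a constant.

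Suppose the constant is less than $\frac1{10}$. By Fubini's Theorem we can surround any given compact subset by a circle on which $|g|<\de/10$ and $r\int|\d g|^2\ls b^2$. Inside the circle, Stokes' Theorem gives $\int(|\pd g|^2-|\bar\pd g|^2)=O(b^2)$. The equation for the cores gives $|\bar\pd g|\ls r|\d g|+|g|$, and also $\int|g|^2\ls r^2(\de^2+\int|\d g|^2)$. Together these imply $\int|\d g|^2\ls b^2$. Interior estimates now give (b).
\end{proof}

\begin{lem} Assume \eqref{hyp}. Let $U_0\Subset U_1$ be balls, or spherical shells, centred at $x\in\Sp^6$, whose radii are fixed multiples of $r$. Suppose that $U$ contains the $\de$-neighbourhood of $U_1$, and that each point of $\supp Y\cap U_1$ is the centre of a piece of radius comparable to $r$ and height $O(b)$.

Let $P$ be a component of $\supp Y\cap U_0$. Then $r^{-1}(P-x)$ subconverges to a subset of a complex line. Suppose this line passes through $0$, and take it as the $z$-axis. Then $z:P\to\C$ lifts continuously to a connected finite cover of a disc or annulus slightly larger than $U_0\cap\{w=0\}$. On this cover there is a $\C^2$-valued function $\ga$ such that:
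\begin{itemize}
\item[{\rm(i)}] $|w-\ga|\ls b$ on $P$, $\d\ga\to0$, and $\ga$ is locally within $O(b)$ in $C^3$ of a $J$-holomorphic graph;
\item[{\rm(ii)}] for each deck transformation $\ka\ne1$ we have $|\ga\circ\ka-\ga|\ge\de/20$ outside a set of area $o(r^2)$.
\end{itemize}
\label{join}
\end{lem}

\begin{proof} Cover a neighbourhood of $\overline U_0$ by boundedly many small balls. Each component of $\supp Y$ in one of the doubled balls lies well inside a piece, and boundedly many such components suffice. So we may work with a fixed finite number of pieces, contained in $U_1$. By Lemma \ref{cores}(a) each converges to part of a line.

If two pieces share a point well inside both, then near it their intersection is again a piece, of positive degree. So they have the same limit line, and their cores differ by $O(b)$ on a disc of size $r$. As $P$ is connected, this proves the first claim.

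Consider all of our pieces which have this limit line. Call two of them {\it equivalent} if their discs overlap and their cores differ by $O(b)$ on compact subsets of the overlap. By Lemma \ref{cores}(b) it is enough that this holds on some open subset. So equivalence is transitive on triple overlaps, and gluing the discs of equivalent pieces gives a Hausdorff surface over the $z$-plane. A piece has a point over each $z$ in its disc, and this point lies well inside an equivalent piece. So over a slightly larger domain than $U_0\cap\{w=0\}$ the surface is a finite cover, and $P$ lifts to one component. Joining the cores by a partition of unity gives $\ga$, and (i).

For (ii), Lemma \ref{cores}(b) shows that $\min(|\ga\circ\ka-\ga|/\de,\frac1{10})$ converges in measure to a constant. If this were less than $\frac1{10}$, we would have $\ga\circ\ka-\ga=c+O(b)$ with $c$ constant. Summing over the powers of $\ka$ would give $c=O(b)$. The two sheets would then be equivalent, a contradiction.
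\end{proof}

\subsection{Existence of pieces}

\begin{prop} There are $\eta_0,C>0$ with the following property. Suppose that $p\in\supp Y$, $\de/\eta_0\le r\le\eta_0$ and $\nu(B_{50r}(p))\le\eta_0$. Then $p$ is the centre of a piece of radius $r$ and height at most $Ca$, where $a^2=\de^2\bigl(\nu(B_{50r}(p))+r^2\bigr)$.
\label{exist}
\end{prop}

\begin{proof} If not, there is a sequence with $a\ll h\ll\de\ll r\to0$ in which $p$ is not the centre of a piece of radius $r$ and height $h$. For $q\in\supp Y\cap B_{40r}(p)$, let $\rho(q)$ be the supremum of the radii of pieces centred at $q$ with height $h$ and $|\d\ga|\le\frac12$. Then $\rho(p)\le r$.

We first claim that $\rho/h\to\infty$ uniformly. Dilate $Y$ by $h^{-1}$ about any such point $q$. As $a\ll h$, the limit is a holomorphic chain, and by \eqref{tilt} its tangent plane is constant. So it is a finite union of parallel lines. The supports converge, by the lower mass bound, and the claim follows from $(*)$.

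Start with $q=p$. Whenever there is $q'\in B_{10\rho(q)}(q)$ with $\rho(q')<\frac12\rho(q)$, replace $q$ by $q'$. This stops at a point $q\in B_{20r}(p)$. With $s=\rho(q)$, we then have $\rho\ge s/2$ on $\supp Y\cap B_{10s}(q)$.

Take a piece of radius $s/3$ and height $h$ centred at any point of this set, and let $S$ be its limit from Proposition \ref{thin}. Suppose that over some disc $\supp S$ consists of disjoint graphs $f_1,\ldots,f_k$. Then over any smaller disc the piece splits into $k$ pieces of height $o(h)$, with cores $\ga+hf_j+o(h)$ provided by $(*)$. Lemma \ref{cores}(b), with $b=o(h)$, shows that each $f_j-f_l$ is constant. By analytic continuation, $\supp S$ consists of parallel graphs over the whole disc.

So every point of $\supp Y\cap B_{10s}(q)$ is the centre of a piece of radius $s/4$ and height $o(h)$. Apply Lemma \ref{join} to the component of $q$ in $\supp Y\cap B_{5s}(q)$. The cover of a disc is trivial, and we can correct $\ga$ using $(*)$. This gives a piece centred at $q$ with radius $2s$, height $o(h)$ and $\d\ga\to0$, which contradicts $\rho(q)=s$.
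\end{proof}

\section{Reduction to bounded genus}
\label{s5}

We now take a sequence of cycles $X$ with $\de\to0$, regularize them to $Y$, and replace $Y$ by a surface of bounded topology.

\subsection{Dividing up the sphere}

Among the balls of radius at least $\de$ with $\nu>\eta_0$, choose disjoint ones successively, each having at most twice the infimum of the radii still available. By Proposition \ref{pairs} we choose boundedly many. Let $\mathcal X$ be the set of their centres, or any one point if there are none. A ball $B_r(p)$ with $r\ge\de$ and $\nu>\eta_0$ meets a chosen ball of radius at most $2r$. So Proposition \ref{exist} applies at every $p\in\supp Y$ with $\dist(p,{\mathcal X})\gg\de$, with radius comparable to $\dist(p,{\mathcal X})$.

For $x\in\mathcal X$ and $r_j=2^{-j}$, define the {\it cell} $A_j=\{r_{j+1}\le|p-x|\le r_j\}$, and put
\[
U_j^k=\{2^{-k}r_j<|p-x|<2^kr_j\},\qquad a_j^2=\de^2\bigl(\nu(U_j^4)+r_j^2\bigr).
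\]
Then $\sum_ja_j^2\ls\de^2$. Order $\mathcal X$ and fix a small $\eta_1>0$. Call $A_j$ {\it good} if:
\begin{itemize}
\item[(a)] $\de/\eta_1\le r_j\le\eta_1$;
\item[(b)] $\nu(U_j^4)+\int_{U_j^4}|(p-x)^\perp|^2|p-x|^{-4}\le\eta_1$, where $\perp$ now means the part normal to $Y$;
\item[(c)] every other point of $\mathcal X$ is either at distance at least $100r_j$ from $x$, or is within $r_j/100$ of $x$ and comes later in the order.
\end{itemize}
By Proposition \ref{pairs} and the monotonicity formula, (b) fails for boundedly many $j$. So the good cells form boundedly many runs of consecutive cells, which are disjoint by (c). We keep those runs whose length tends to infinity, and call them {\it shells}.

Remove the shells from $\Sp^6$, except for two cells at each end. What remains has boundedly many components $V$. On each of them $\dist(\,\cdot\,,{\mathcal X})+\de$ is comparable to a single number $R$, and $V$ has diameter $O(R)$. For otherwise $V$ would contain an unboundedly long run of good cells.

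\subsection{The shells}

Let $A_j$ be good. We claim that if $\eta_1$ is small enough, each component of $\supp Y\cap U_j^2$ lies within $O(a_j)$ of an immersed annulus $\Gamma$, the graph of a function $\ga$ as in Lemma \ref{join} with $b=a_j$. The constants are independent of $j$, and the quantities which tend to zero in that lemma are as small as we please. If not, we could take counterexamples with $\eta_1\to0$. Proposition \ref{exist} would provide the hypotheses of Lemma \ref{join}, and by (b) the limit line would pass through $0$, a contradiction.

Let $A_j$ and $A_{j+1}$ be good, and let $P$ be a component of $\supp Y\cap U_j^2\cap U_{j+1}^2$ meeting $A_j$. It lies over an annulus $\Gamma$ of level $j$, and an annulus $\Gamma'$ of level $j+1$. Regard both as covers of the same flat annulus. Then $P$ has positive degree over one component of their fibre product, on which $\Gamma$ and $\Gamma'$ therefore differ by $O(h_j)$ in $C^3$, where $h_j=a_j+a_{j+1}$.

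For small $\eta_1$ this distance is much less than $\de/20$. So by Lemma \ref{join}(ii) this component maps bijectively to both $\Gamma$ and $\Gamma'$ over $A_j$. We may therefore interpolate, to get an annulus $\Gamma_P$ in $A_j$ which equals $\Gamma$ near radius $r_j$ and $\Gamma'$ near radius $r_{j+1}$. It has defect $O(h_j^2)$.

Let $\pi(p)$ be the nearest point to $p\in P\cap A_j$ on the corresponding branch of $\Gamma_P$, within the same sphere about $x$. Near radius $r_j$ this depends only on $\Gamma$. So $\pi$ is a Lipschitz map on the part of $\supp Y$ in the shell, and it pushes $Y$ forward to $\sum m_P\Gamma_P$ with integers $m_P>0$. For each $\Gamma$, the $m_P$ attached to either side of it have the same sum, namely the degree over $\Gamma$. Hence $\sum m_P\Gamma_P$ can be assembled into boundedly many annuli running the whole length of the shell. Their total defect is $O(\sum h_j^2)=O(\de^2)$.

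Define $f:\supp Y\to\Sp^6$ to be the identity outside the shells, and $\pi$ on all cells of a shell but the first and last. In these two cells we interpolate along short geodesics, using a radial cutoff function and the projection to the annuli $\Gamma$ of the adjoining level. In the tube of a piece meeting $A_j$, each stage $f_t$ of the geodesic homotopy from the identity to $f$ satisfies
\begin{equation}
|\pd_tf_t|\ls h_j,\qquad|(f_t)_*T-T_0|\ls|T-T_0|+h_j/r_j.
\label{squash}
\end{equation}
Boundedly many pieces cover each cell. So \eqref{pt2} and \eqref{cacc} give
\[
|F(f_*Y)-F(Y)|\ls{\textstyle\sum}\,h_j^2\ls\de^2.
\]

\subsection{The remaining regions}

Consider a region $V$ of size $R$. If $R\ls\de$, then $f_*Y$ has mass $O(\de^2)$ there. We delete this part and cap the adjacent annuli by cones, which have area $O(\de^2)$.

Suppose instead that $R\gg\de$. Near $V$, the support of $Y$ is covered by boundedly many pieces of radius comparable to $R$ and height $O(\de)$. After dilation by $R^{-1}$ their cores converge smoothly to real analytic discs. Identifying equal germs of these discs gives an immersed surface. Let $L$ be its compact part lying over $V$, whose boundary circles lie in the shells. Pieces with a common point have the same limit germ. So projection to the nearest point of the limit disc is a well-defined map $\Pi$ to this surface, and $\Pi\circ f$ makes sense on $\supp Y$ near $V$.

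Triangulate $L$ so finely that the part of $\supp Y$ over a neighbourhood of each triangle splits into boundedly many open and closed sets, each inside one piece. In the tube of that piece use $(\Pi,v)$ as coordinates, at the original scale. This does not alter $T_0$. By \eqref{cacc} and \eqref{squash} the excess of $f_*Y$, computed without cancellation, is $O(\de^2)$.

By the coarea formula we may move the triangulation slightly so that the slices of $Y$ by $\Pi\circ f$ have two properties. The slices over the vertices have bounded mass. The slices over the edges are integral 1-currents, and in each tube the length of their image under $f$ exceeds the signed length of their projection by $O(\de^2/R)$. Split each edge slice into paths and loops. By the first property there are boundedly many paths.

For each triangle, join the paths over its three sides into closed curves. Each of these curves, and each loop, lies in one piece. Identify the triangle with a round disc by a bi-Lipschitz map, and fill the images of the curves and loops under $f$ using Lemma \ref{cone}. We use these discs in place of $f_*Y$ over the triangle. They have total excess $O(\de^2)$, and so defect $O(\de^2)$ by \eqref{pt1}. The change in $F$ is $O(\de^2)$, exactly as in \eqref{vert}. The discs filling the loops form spheres of total area $O(\de^2)$, which we discard.

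Over an edge in $\pd L$, the map $f$ sends each path or loop into an arc on one of the long annuli. No path runs backwards along the whole edge, since $\de^2/R\ll R$. So each can be deformed within its arc, sweeping out no area, either to the arc or to a point. The arcs obtained are precisely those bounding the remaining parts of the long annuli.

We now have boundedly many polygons and annuli, with their sides identified in pairs. They define a Lipschitz map to $\Sp^6$ from a closed oriented surface of bounded topology, whose area exceeds $F$ by $O(\de^2)$. Approximate it in $W^{1,2}$ by a smooth map $u$. Give the surface the conformal structure of $u^*g_{\Sp^6}+\ep g_0$, for a fixed metric $g_0$. As $\ep\to0$, the energy tends to the area. Recalling \eqref{reg1}, we have proved:

\begin{thm} Let $X_i$ be cycles of bounded mass with $D(X_i)\le\de_i^2$, where $0<\de_i\to0$. Then for a subsequence there are closed Riemann surfaces $\Sigma_i$ of fixed topological type, and smooth maps $u_i:\Sigma_i\to\Sp^6$, such that
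\[
D(u_i)+|F(u_i)-F(X_i)|\ls\de_i^2.
\]
\label{genus}
\end{thm}

\section{Harmonic maps on a neck}
\label{s6}

Fix $x\in\Sp^6$. Let $\mathcal W$ be the Banach space of maps $f:\Sp^1\to T_x\Sp^6$ whose Fourier coefficients satisfy $\sum(1+|k|)|f_k|<\infty$. For $0<|\tau|<1$ define the {\it neck}
\[
N_\tau=\{(z,w)\in\C^2:zw=\tau,\ |z|,|w|\le1\}.
\]
Call a harmonic map {\it small} if it is continuous up to the boundary and takes values in a fixed small ball about $x$. For boundary values near $x$, one exists by minimizing energy. It is unique by J\"ager and Kaul \cite{JK}, whose theorem applies to a sufficiently small ball in any compact target, independently of the domain.

\begin{thm} There is a real analytic map ${\mathcal U}(f,f',\ep,\rho;z,w,t)$ to $\Sp^6$, defined for $(f,f',\ep,\rho)$ near $0$ in ${\mathcal W}^2\times\R\times\C$ and for $|z|,|w|<1$ and $-1<t<2$, with the following properties.
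\begin{itemize}
\item[{\rm(a)}] If $\ep=1/\log|\tau|$ and $\rho=\tau\log|\tau|$, then setting $t=\ep\log|z|$ gives the small harmonic map on $N_\tau$ equal to $\exp_xf$ on $|z|=1$ and $\exp_xf'$ on $|w|=1$.
\item[{\rm(b)}] For fixed $r_0<1$, the energy of this map on $\{|z|,|w|\le r_0\}$ is the value of a real analytic function of $(f,f',\ep,\rho)$, defined for $\ep,\rho$ near $0$.
\item[{\rm(c)}] ${\mathcal U}(f,0,0,0;z,0,0)$ is the small harmonic map on the unit disc with boundary values $\exp_xf$.
\end{itemize}
\label{neck}
\end{thm}

\begin{proof} Let $L_p$ be left multiplication by $p$ on $\Oct$. The embedding $p\mapsto L_x^{-1}L_p$ of $\Sp^6$ in ${\rm U}(8)$ is totally geodesic. So it is enough to treat maps to ${\rm U}(8)$ near $1$, with $f,f'$ taking values in ${\mathfrak u}(8)$, and then compose with an analytic retraction onto $\Sp^6$. By uniqueness, the retraction does nothing in (a) and (c).

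Let $\mathcal A$ be the algebra of $8\times8$ matrix functions of $\la\in\Sp^1$ with absolutely convergent Fourier series, and ${\mathcal A}^+$ the subalgebra with no negative powers of $\la$. Then $\mathcal A$ is the direct sum of ${\mathcal A}^+$ and $\{K:K^*=-K,\ K(1)=0\}$. By the inverse function theorem, each $\Phi$ near $1$ factors analytically as ${\rm e}^K\Phi_+$, with $K$ in the second summand and $\Phi_+\in{\mathcal A}^+$. Put $\Xi(\Phi)=K(-1)$. The derivative of $\Xi$ at $1$ vanishes on ${\mathcal A}^+$, and sends $\la^{-1}y$ to $-2(y-y^*)$. The same argument works in the algebra of $\mathcal A$-valued functions on a circle, with the norm used for $\mathcal W$.

To a summable sequence $R=(R_k)_{k\in\mathbb Z}$ we associate the function
\[
R(z,w)=R_0+\sum_{k>0}\bigl(R_kz^k+R_{-k}w^k\bigr).
\]
On $N_\tau$, multiplication of such functions corresponds to the product
\[
(R*_\tau H)_k=\sum_{j+l=k}\tau^{(|j|+|l|-|k|)/2}R_jH_l,
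\]
which depends analytically on $\tau$ for $|\tau|<1$. Our unknowns are:
\begin{itemize}
\item a sequence $R$ in $\mathcal A$, with $\sum(1+|k|)|R_k|<\infty$ and $R_0=1+\la^{-1}y$ for some $y\in{\mathfrak u}(8)$;
\item a summable sequence $H$ of constant matrices, with $H_0=0$;
\item loops $A\in\mathcal A$ and $B\in\la^{-1}{\mathcal A}^+$, with $A^*=A$ and $A(\pm1)=0$.
\end{itemize}
Put $\tau=\ep\rho$, and consider the equations
\begin{gather}
kR_k+\ep(AR_k-R_kB)=\la^{-1}(R*_\tau H)_k\qquad\text{for }k\ne0,\label{n1}\\
AR_0-R_0B=\la^{-1}\rho\sum_{k\ne0}\tau^{|k|-1}R_kH_{-k},\label{n2}\\
\Xi\bigl(R(\xi,\tau/\xi)\bigr)=f(\xi),\quad\Xi\bigl({\rm e}^AR(\tau/\xi,\xi)\bigr)=f'(\xi)\qquad\text{for }|\xi|=1.\label{n3}
\end{gather}
They are analytic. When $(f,f',\ep,\rho)=0$ they have the solution $R=1$, $H=A=B=0$.

We claim that the linearization there is invertible. Equation \eqref{n1} prescribes $k\dot R_k-\la^{-1}\dot H_k$, and so gives $\dot R_k$ in terms of $\dot H_k$. Equation \eqref{n2} prescribes $\dot A-\dot B$. This fixes the coefficients of $\la^j$ in $\dot A$ for $j\le-2$, and hence for $j\ge2$. The conditions at $\la=\pm1$ then fix $\dot A$ up to adding $(\la^{-1}-\la)c$, with $c\in{\mathfrak u}(8)$. In \eqref{n3}, the nonconstant Fourier modes determine all the $\dot H_k$, and the constant modes determine $\dot y$ and $\dot y+c$. This proves the claim. So there is a solution depending analytically on $(f,f',\ep,\rho)$, and we define
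\[
{\mathcal U}=\exp\Xi\bigl({\rm e}^{tA}R(z,w)\bigr).
\]

In case (a), $t$ runs from $0$ at $|z|=1$ to $1$ at $|w|=1$, so \eqref{n3} gives the boundary values. On the universal cover of $N_\tau$ put $\Phi=\exp(\ep A\log z)R$. Equations \eqref{n1} and \eqref{n2} say that
\[
\Phi^{-1}\d\Phi=(\ep B+\la^{-1}H)\,\d z/z.
\]
Write $\be$ for the coefficient of $\la^{-1}$ in this holomorphic 1-form. Factor ${\rm e}^{tA}R={\rm e}^K\Phi_+$. Then $\Phi=V\Phi_+$, where $V=\exp(i\ep A\arg z)\,{\rm e}^K$ is unitary, with $V(1)=1$ and $V(-1)={\mathcal U}$. Now
\[
V^{-1}\d V=\Phi_+(\Phi^{-1}\d\Phi)\Phi_+^{-1}-\d\Phi_+\,\Phi_+^{-1}
\]
takes values in $\la^{-1}{\mathcal A}^+$, is skew-Hermitian, and vanishes at $\la=1$. So it equals $(\la^{-1}-1)\al-(\la-1)\al^*$ for a $(1,0)$-form $\al$. The coefficients of $\la^{\pm1}$ in the Maurer--Cartan equation give $\d(\al+\al^*)=0$. As ${\mathcal U}^{-1}\d\,{\mathcal U}=-2(\al-\al^*)$, this is the harmonic map equation. This proves (a). Part (c) is the same, with $\Phi=R(z,0)$.

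For (b), write $\Phi_+=\Phi_0(1+\la\Phi_1+\cdots)$. Comparing coefficients gives $\al=\Phi_0\be\Phi_0^{-1}$ and $\al^*=\Phi_0(\bar\pd\Phi_1)\Phi_0^{-1}$. So the energy density is a constant multiple of $\tr(\al\w\al^*)=-\d\tr(\be\Phi_1)$, where $\be$ and $\Phi_1$ are single-valued. The energy is therefore an integral over $|z|=r_0$ and $|w|=r_0$. On these circles $t$ equals $\ep\log r_0$ and $1-\ep\log r_0$, and the integrand is analytic in the data.
\end{proof}

\section{The \L ojasiewicz inequality}
\label{s7}

In this section $u_i:\Sigma_i\to\Sp^6$ are smooth maps from closed Riemann surfaces of fixed topological type, with $F(u_i)\to F_0$ and $D(u_i)\ls\de_i^2$, where $0<\de_i\to0$. We fix a small constant $\eta>0$.

\subsection{Choosing the domains}

Add marked points to make $\Sigma_i$ stable. By Deligne--Mumford compactness \cite{ACG} there is a proper holomorphic family $\mathcal C$ of nodal curves over a ball, with $\Sigma_i\cong{\mathcal C}_{b_i}$ and $b_i\to0$. Near a smooth point of ${\mathcal C}_0$ it has coordinates $(z,b)$, and near a node it has the form $zw=\tau(b)$. The energy densities converge to a measure on ${\mathcal C}_0$.

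We may arrange that all atoms of this measure are less than $\eta$. For suppose there is an atom of mass $m\ge\eta$ at $p$. Take neighbourhoods in $\Sigma_i$ which shrink to $p$ and have energy tending to $m$, and regard them as subsets of $\Sp^2$ using $z$. By Hersch's lemma \cite{Her} there are M\"obius maps $\mu_i$ moving their centres of energy to $0\in\R^3$. Then $\mu_i^{-1}(a)\to p$ for all but at most two $a\in\Sp^2$. Add three such points as new marked points. In the new limit there is a component on which $\mu_i$ converges to an isomorphism, so every atom over $p$ has mass at most $m/2$. Finitely many repetitions suffice.

\begin{lem} There is $c\in(0,1)$ with the following property. Let $u$ map a cylinder to $\Sp^6$ with small energy $E$ and defect $D$. Then its energy on a unit subcylinder at distance $s$ from the nearer end is $O(D+E{\rm e}^{-4cs})$.
\label{decay}
\end{lem}

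\begin{proof} Let $e(s)$ be the energy on the concentric subcylinder of length $2s$. If $e'(s)$ is small, cap both ends by discs of energy $O(e'(s))$. By the isoperimetric inequality the resulting sphere has $|F|\ls(e+e')^{3/2}$. So $e\le2D+Ce'$. This also holds when $e'(s)$ is not small, and we integrate it.
\end{proof}

At each node choose coordinates so that $u$ has energy less than $\eta$ on $\{|z|,|w|\le3\}$. On the {\it middle annulus} ${\rm e}^{-1}\le|z|/|\tau|^{1/2}\le{\rm e}$ its energy is $O(\de^2+|\tau|^{2c})$. If $|\tau|^c\ls\de$, we cut $\Sigma$ along a suitable circle there, and extend $u$ over the two resulting discs in the $z$- and $w$-planes with energy $O(\de^2)$. This changes $E$ and $F$ by $O(\de^2)$. The new surfaces are fibres of the family obtained from $\mathcal C$ by replacing the neck by two discs. So we may suppose that
\begin{equation}
\de\ll|\tau|^c\qquad\text{at every node.}
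\label{long}
\end{equation}

Choose finitely many charts, indexed by $\al$, each a disc or a neck. Write $V_\al(r)$ for the part where $|z|\le r$, or $|z|,|w|\le r$. We require that the interiors of the $V_\al(\frac12)$ cover ${\mathcal C}_0$, that $u$ has energy less than $\eta$ on $V_\al(3)$, and that each node lies in just one $V_\al(3)$. Take a partition of unity $\chi_\al$ subordinate to the interiors of the $V_\al(\frac12)$, made by normalizing $C^3$ semialgebraic cutoff functions. Fix $r_0$ so that $\chi_\al=1$ on $V_\al(r_0)$ for each neck. The complement of these sets will be called the {\it thick part}.

\subsection{Harmonic replacement}

In each chart choose boundary circles with radii in $[2,3]$ on which $\int|\d u|^2\ls\eta$. Their images lie within $O(\eta^{1/2})$ of a fixed point $x_\al$. For a neck this uses Lemma \ref{decay}, which shows that the mean of $u$ over circles varies by $O(\eta^{1/2}+\de|\log|\tau||)$, together with \eqref{long}. Let $h=h_\al$ minimize energy with these boundary values. It is harmonic, with values within $O(\eta^{1/2})$ of $x_\al$. We compare $u$ with $h$ by energy convexity, as in \cite{CM}.

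\begin{lem} With $v=u-h$, we have $\int\bigl(|\d v|^2+|\d h|^2|v|^2\bigr)+D(h)\ls\de^2$.
\label{replace}
\end{lem}

\begin{proof} We have $\an{h,x_\al}\ge1-\theta$ for some $\theta\ls\eta$. The function $k=\an{h,x_\al}-1+2\theta$ is positive, and $-\Delta k\ge|\d h|^2k/4\theta$. As $v$ vanishes on the boundary, it follows that $\int|\d h|^2|v|^2\le4\theta\int|\d v|^2$. Since $2\an{h,v}=-|v|^2$,
\[
E(u)-E(h)={\textstyle\frac12\int}\bigl(|\d v|^2-|\d h|^2|v|^2\bigr).
\]
Integration by parts gives
\[
F(u)-F(h)=\int3\vp(v,h_x,h_y)+\tfrac32\bigl(\vp(v,v_x,h_y)+\vp(v,h_x,v_y)\bigr)+\vp(v,v_x,v_y).
\]
Now $h_x\times h_y=|h_x|^2h+O(|\d h|\,|h_y-h\times h_x|)$. So all terms but the last contribute $O\bigl(\theta^{1/2}(\int|\d v|^2+D(h))\bigr)$. The last contributes $O\bigl((\int|\d v|^2)^{3/2}\bigr)$, by the isoperimetric inequality. For small $\eta$, subtraction gives $\int|\d v|^2+D(h)\ls D(u)$.
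\end{proof}

By Poincar\'e's inequality and interior estimates, $h_\al-h_\be=O(\de)$ in $C^3$ on $V_\al(\frac32)\cap V_\be(\frac32)$ for $\al\ne\be$.

\subsection{A finite-dimensional family}

Let $y_i$ be the collection of restrictions of the $\exp_{x_\al}^{-1}h_\al$ to the circles $\pd V_\al(1)$. It lies in a finite product $\mathcal Y$ of spaces $\mathcal W$. Its components are $O(\eta^{1/2})$ in $C^3$, so $y_i\to y_\infty$ in $\mathcal Y$, and Theorem \ref{neck} applies near $y_\infty$.

Introduce parameters $p=(b,\ep_\al,\rho_\al)$, with $\al$ running over the necks. Call $p$ {\it admissible} if for each neck $\tau_\al=\tau_\al(b)$ is nonzero, $\ep_\al=1/\log|\tau_\al|$ and $\rho_\al=\tau_\al\log|\tau_\al|$. The $b_i$ determine admissible $p_i\to0$.

For admissible $p$, Theorem \ref{neck} gives harmonic maps $U_\al(y,p)$ on $V_\al(1)\cap{\mathcal C}_b$, and $U_\al(y_i,p_i)=h_\al$. On the two sides of a neck we can write $t$ as $\ep\log|z|$ and $1-\ep\log|w|$. So away from the nodes $U_\al$ extends analytically to all $(y,p)$ near $(y_\infty,0)$.

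Define $K(y,p)\in\mathcal Y$ to be $\sum_\be\chi_\be\exp_{x_\al}^{-1}U_\be(y,p)$ on each circle of $\pd V_\al(1)$, with the $\chi_\be$ evaluated at $b=0$. Then $K$ is analytic as a map into $C^3$, which embeds compactly in $\mathcal W$. So the derivative of $y-K(y,p)$ with respect to $y$ at $(y_\infty,0)$ is Fredholm. Let $Q$ be a projection onto its image. We have $y_i-K(y_i,p_i)=O(\de_i)$. By the implicit function theorem,
\[
Z=\bigl\{(y,p):Q(y-K(y,p))=0\bigr\}
\]
is a finite-dimensional analytic manifold near $(y_\infty,0)$, and it contains points $s_i=(y_i',p_i)$ with $y_i'-y_i=O(\de_i)$.

Let $\mathcal Z$ be the set of admissible points in a small closed coordinate cube in $Z$. For $s\in\mathcal Z$, define $U_s:{\mathcal C}_b\to\Sp^6$ by normalizing $\sum\chi_\al U_\al$ to have length one. Write $\Delta U+|\d U|^2U$ for its tension and $\an{U_z,U_z}\d z^2$ for its Hopf differential. Measuring the latter on necks in the cylindrical metric, define
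\[
d(s)=\sup_{\text{thick part}}\bigl(|\text{tension}|+|\text{Hopf}|\bigr)
+\sum_{\text{necks}}|\tau_\al|^{-c}\sup_{\text{middle annulus}}|\text{Hopf}|.
\]

\begin{lem} We have $d(s_i)\ls\de_i$ and $|E(U_{s_i})-F(u_i)|\ls\de_i^2$.
\label{close}
\end{lem}

\begin{proof} Write $U=U_{s_i}$. On the thick part of $V_\al(\frac12)$ we have $U-h_\al=O(\de)$ in $C^2$. On a neck, the analyticity of $\mathcal U$ gives $U-h_\al=O(\de)$, with gradient $O(\de(|z|+|w|+|\ep|))$ in the cylindrical metric. The neck has length $1/|\ep|$, so $\int|\d(U-h_\al)|^2\ls\de^2$. Hence the tension of $U$ is $O(\de)$, and $D(U)\ls\de^2$.

The Hopf differential of a harmonic map is holomorphic, and on any region its $L^1$ norm is $O(E^{1/2}D^{1/2})$. Applied to $h_\al$, this gives the bound $O(\de)$ on the thick part. Applied to $U$ near a middle annulus, with Lemma \ref{decay} and \eqref{long}, it gives $O(|\tau|^c\de)$. Thus $d(s_i)\ls\de_i$.

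Finally, with $v=u-U$,
\[
E(u)-E(U)={\textstyle\frac12\int}\bigl(|\d v|^2-|\d U|^2|v|^2\bigr)-{\textstyle\int}\an{\Delta U+|\d U|^2U,v}.
\]
Each term is $O(\de^2)$, by Lemma \ref{replace} and the estimates above.
\end{proof}

Let $s(t)$ be a $C^1$ path in $\mathcal Z$. Trivialize the thick parts smoothly, preserving the coordinates $z,w$ near their boundaries. On each neck, absorb the change in $\log\tau_\al$ in the middle annulus. The complex structure then varies by $O(|\dot s|)$ on the thick part, by $O(|\dot\tau_\al/\tau_\al|)$ on the middle annuli, and not at all elsewhere. The first variation of energy pairs this with the Hopf differential, and pairs $\dot U$ with the tension, which vanishes outside the thick part. So
\begin{equation}
\Bigl|\frac{\d}{\d t}E(U_s)\Bigr|\ls d(s)\Bigl(|\dot s|+\sum_\al\Bigl|\frac{\d}{\d t}\bigl(|\tau_\al|^{c-1}\tau_\al\bigr)\Bigr|\Bigr).
\label{first}
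\end{equation}

\subsection{Proof of the inequality}

We use the structure $\R_{\rm an,exp}$ generated by restricted analytic functions and $\exp$. By van den Dries and Miller \cite{DM} it is o-minimal, and every definable function is bounded near $+\infty$ by an iterate of $\exp$. We also use cell decomposition and definable choice \cite{vdD}.

The set $\mathcal Z$ and the function $d$ are definable, by Theorem \ref{neck}. So is $E(U_s)$. On the necks this is Theorem \ref{neck}(b). On the thick part it is the theorem of Comte, Lion and Rolin \cite{CLR} that integrals of globally subanalytic families are definable in $\R_{\rm an,exp}$.

Any bounded definable function $L(t)$ satisfies
\begin{equation}
|L'(t)|\ls g_k(t)/t^2\qquad\text{as $t\to0$, for some }k.
\label{hardy}
\end{equation}
For if $L$ is not constant, then exponential boundedness, applied to its inverse, gives $L(t)-L(0+)=o(1/\ell_k)$ for some $k$. The ratio $L'/(1/\ell_k)'$ is definable, so it has a limit, which is $0$ by l'H\^opital's rule.

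Put ${\mathcal E}_t=\{E(U_s):s\in{\mathcal Z},\ d(s)\le t\}$, and let $e(t)\in{\mathcal E}_t$ be definable. Choose a definable path with $d(s(t))\le t$ and $E(U_{s(t)})=e(t)$. It is $C^1$ for small $t$. By \eqref{first} and \eqref{hardy} we have $|e'(t)|\ls g_k(t)/t$ for some $k$. As $g_k(t)/t$ is increasing,
\begin{equation}
|e(t)-e(0+)|\ls g_k(t).
\label{branch}
\end{equation}

For small $t$, the set ${\mathcal E}_t$ is a finite union of points and intervals depending definably on $t$. The length of each interval tends to zero, as otherwise it would contain a function $e_0+t^{1/2}$, contradicting \eqref{branch}. Apply \eqref{branch} to the points, and to the two points trisecting each interval. We find that ${\mathcal E}_t$ lies within $O(g_k(t))$ of a fixed finite set, for some $k$.

By Lemma \ref{close}, $F_0$ belongs to this set, and $|F(u_i)-F_0|\ls g_k(\de_i)$ along our subsequence. We combine this with Theorem \ref{genus} and \eqref{G}. As the argument applies to every subsequence, we have proved:

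\begin{thm} Let $X_i$ be closed integral $2$-currents in $\Sp^6$ with $F(X_i)\to F_0$ and $D(X_i)=O(\de_i^2)$, where $0<\de_i\to0$. Then $|F(X_i)-F_0|=o\bigl(G(\de_i)\bigr)$.
\label{loj}
\end{thm}

\section{Uniqueness of tangent cones}
\label{s8}

\subsection{The main theorem}

\begin{thm} {\rm(a)} Let $N$ be a special Lagrangian $3$-fold in a Calabi--Yau $3$-fold, or an associative $3$-fold in a $7$-manifold with a $G_2$-structure. Then $N$ has a unique tangent cone at every point of its support.

{\rm(b)} Let $N$ be a special Lagrangian $3$-fold in $\C^3$, or an associative $3$-fold in $\R^7$, whose mass in $B_r(0)$ is $O(r^3)$ as $r\to\infty$. Then $N$ has a unique tangent cone at infinity.
\label{main}
\end{thm}

\begin{proof} It is enough to treat associative 3-folds. For (a), use normal coordinates $x\in\R^7$ at the given point, in which the $G_2$-structure is standard up to $O(|x|)$. By monotonicity, $N$ has mass $O(r^3)$ in $B_r(0)$. Put $\pi(x)=x/|x|$. For almost every $r$, the image under $\pi$ of the slice of $N$ by $|x|=r$ is a cycle $X_r$. If $N_{r,r'}$ is the part of $N$ with $r<|x|<r'$, then
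\begin{equation}
X_{r'}-X_r=\pd\bigl(\pi_*N_{r,r'}\bigr).
\label{slices}
\end{equation}

Write the tangent plane of $N$ as $n\w e_1\w e_2$, in an orthonormal basis with $e_1,e_2\perp x$ and $\an{n,x/|x|}=\cos\theta\ge0$. As $n=e_1\times e_2+O(|x|)$,
\[
\si_{\pi(x)}(e_1,e_2)=\cos\theta+O(|x|),\qquad
(\pi^*\vp)(n,e_1,e_2)=|x|^{-3}\bigl(\sin^2\theta+O(|x|)\bigr).
\]
Hence \eqref{slices} gives
\begin{equation}
F(X_{r'})-F(X_r)=3\int_{N_{r,r'}}|x|^{-3}\sin^2\theta+O(r').
\label{mono}
\end{equation}
By Stokes' Theorem $F(X_r)=3r^{-3}\int_{N\cap B_r}\vp$, which is bounded. So it has a limit $F_0$ as $r\to0$. Put $r_j=2^{-j}$, and define
\[
\de_j^2=2^{-j}+\int_{N_{r_{j+1},r_j}}|x|^{-3}\sin^2\theta,\qquad R_j=\sum_{k\ge j}\de_k^2<\infty.
\]

As $1-\cos\theta\le\sin^2\theta$, the coarea formula gives a slice $X_j$, at a radius between $r_{j+1}$ and $r_j$, with $D(X_j)\ls\de_j^2$. By \eqref{mono} we have $R_j\ls|F(X_j)-F_0|+\de_j^2$. So Theorem \ref{loj} shows that $R_j\le G(\de_j)$ for all large $j$. Therefore
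\[
\de_j=\frac{R_j-R_{j+1}}{\de_j}\le\int_{R_{j+1}}^{R_j}\frac{\d R}{G^{-1}(R)}.
\]
Now $\int_0\d R/G^{-1}(R)=\int_0t^{-1}\,\d G(t)$, which is finite by \eqref{G}. Hence $\sum\de_j<\infty$.

The Jacobian of $\pi$ on $N$ is $|x|^{-3}\sin\theta$. So by the Cauchy--Schwarz inequality, $\M(\pi_*N_{r,r'})\ls\sum_{k\ge j}\de_k$ whenever $r<r'\le r_j$. By \eqref{slices}, the cycles $X_r$ converge in flat norm as $r\to0$. The link of any tangent cone is a limit of such slices, so all tangent cones have the same link. This proves (a).

For (b) we use the annuli $2^j<|x|<2^{j+1}$, and take $F_0$ to be the limit of $F(X_r)$ as $r\to\infty$. The error terms are absent, and the rest of the proof is unchanged.
\end{proof}

\subsection{Discussion}

We did not assume that the $G_2$-structure is torsion-free. So part (a) also covers SL 3-folds in almost Calabi--Yau 3-folds, which are calibrated with respect to a conformally rescaled metric.

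The proof gives no power rate of convergence, since the logarithms of \S\ref{s6} enter the function $G$. It uses dimension three throughout, as it depends on the links being pseudoholomorphic curves. It therefore leaves open the question of uniqueness for SL $m$-folds with $m\ge4$.

\begin{thebibliography}{99}
\bibitem{ACG} E. Arbarello, M. Cornalba and P.A. Griffiths, {\it Geometry of algebraic curves II}, Springer, 2011.
\bibitem{CiLe} M. Cicalese and G.P. Leonardi, {\it A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{CM} T.H. Colding and W.P. Minicozzi II, {\it Width and finite extinction time of Ricci flow}, Geom. Topol. 12 (2008).
\bibitem{CL} T.C. Collins and Y. Li, {\it Uniqueness of some cylindrical tangent cones to special Lagrangians}, Geom. Funct. Anal. 33 (2023).
\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, {\it Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).
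\bibitem{DMS} C. De Lellis, P. Minter and A. Skorobogatova, {\it The fine structure of the singular set of area-minimizing integral currents III}, arXiv:2304.11553.
\bibitem{DPW} J. Dorfmeister, F. Pedit and H. Wu, {\it Weierstrass type representation of harmonic maps into symmetric spaces}, Comm. Anal. Geom. 6 (1998).
\bibitem{vdD} L. van den Dries, {\it Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem{DM} L. van den Dries and C. Miller, {\it On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).
\bibitem{Fed} H. Federer, {\it Geometric measure theory}, Springer, 1969.
\bibitem{HL} R. Harvey and H.B. Lawson, {\it Calibrated geometries}, Acta Math. 148 (1982).
\bibitem{Her} J. Hersch, {\it Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970).
\bibitem{JK} W. J\"ager and H. Kaul, {\it Uniqueness and stability of harmonic maps and their Jacobi fields}, Manuscripta Math. 28 (1979).
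\bibitem{Joy1} D.D. Joyce, {\it On counting special Lagrangian homology $3$-spheres}, Contemp. Math. 314 (2002).
\bibitem{Joy2} D.D. Joyce, {\it Evolution equations for special Lagrangian $3$-folds in $\C^3$}, Ann. Global Anal. Geom. 20 (2001).
\bibitem{King} J.R. King, {\it The currents defined by analytic varieties}, Acta Math. 127 (1971).
\bibitem{KW} B. Krummel and N. Wickramasekera, {\it Analysis of singularities of area minimizing currents}, arXiv:2304.10653.
\bibitem{Kur} K. Kurdyka, {\it On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).
\bibitem{Li} Y. Li, {\it Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.
\bibitem{MPSS} P. Minter, D. Parise, A. Skorobogatova and L. Spolaor, {\it Rectifiability of the singular set and uniqueness of tangent cones for semicalibrated currents}, arXiv:2409.03037.
\bibitem{Rup} M. Rupflin, {\it \L ojasiewicz inequalities for almost harmonic maps near simple bubble trees}, arXiv:2101.05527.
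\bibitem{Sim1} L. Simon, {\it Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Sim2} L. Simon, {\it Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{Sim3} L. Simon, {\it Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).
\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, {\it Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996).
\bibitem{Sze} G. Sz\'ekelyhidi, {\it Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem{Tra} M. Traizet, {\it Opening nodes and the DPW method}, arXiv:1808.01366.
\bibitem{Uhl} K. Uhlenbeck, {\it Harmonic maps into Lie groups}, J. Differential Geom. 30 (1989).
\bibitem{Whi} B. White, {\it Tangent cones to two-dimensional area-minimizing integral currents are unique}, Duke Math. J. 50 (1983).
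\bibitem{Zha} Z. Zhang, {\it Area bounds for the genus and total curvature of simple pseudoholomorphic curves}, arXiv:2611.39204.
\end{thebibliography}
\end{document}
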